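\documentclass[a4paper, 11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathrm{E}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\LD}{\mathrm{LD}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Optimal Model Adequacy Tests for Every Disparity and Every Discrete Reference Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A model adequacy test decides whether the true distribution lies within a divergence $c$ of a model or at least
$c+\Delta$ away from it. We determine the smallest detectable gap $\Delta$ for every reference distribution on a
finite set, every disparity, every sample size and every tolerance from zero up to a fixed limit, to within absolute
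constant factors in the gap and in the sample size. The answer is a variational formula in which the cells interact
only through three linear constraints. It is attained by a sum over the cells whose terms solve a convex program.
In particular, this gives instance-optimal tolerant identity tests without logarithmic losses, for total variation
and for all the power divergences.
\end{abstract}

\section{Introduction and Preliminaries}\label{SEC:intro}

A useful statistical model is seldom exactly true, and a goodness-of-fit test will reject it once the sample is large
enough. Model adequacy tests (MATs) ask whether the true distribution lies in a tube of prescribed radius around the
model. They go back to \cite{HL54}, and were developed for tables of counts by \cite{RCL94} and \cite{LL09}.
\cite{GB16} showed that such tests generate the generalized $S$-divergence (GSD) family, which contains the power
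divergences (PD) of \cite{CR84} and the generalized Kullback-Leibler (GKL) divergences of \cite{PB03}.
They studied the resulting estimators and left the performance of the tests open.

Let $f$ be a given probability mass function on $\{1,\ldots,k\}$, with $k\geq3$ and $f_1\geq\cdots\geq f_k>0$.
(The case $k=2$ is a one-parameter binomial problem.) We measure the departure of the true mass function $g$ from $f$
by a disparity
\begin{equation}
\rho(g,f)=\sum_{x=1}^k f_x\,\phi(g_x/f_x).
\label{EQ:rho}
\end{equation}
Here $\phi$ is any non-negative convex function on $(0,\infty)$ that vanishes only at $1$, and $\phi(0)=\phi(0+)$ may be
infinite. No smoothness is assumed. Table \ref{TAB:phi} lists some examples. We write $\LD(P,Q)=\int\log(dP/dQ)\,dP$
for the likelihood divergence between arbitrary laws. Given $n$ independent observations from $g$, we wish to test
\begin{equation}
H_0:\ \rho(g,f)\leq c \qquad\mbox{against}\qquad H_1:\ \rho(g,f)\geq c+\Delta .
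\label{EQ:MAT}
\end{equation}
A test, possibly randomized, \emph{solves} (\ref{EQ:MAT}) if its error probability is at most $1/3$ throughout both
hypotheses. The \emph{critical gap} $\Delta_n^*(c)$ is the infimum of those $\Delta>0$ for which such a test exists,
with $\inf\emptyset=\infty$. It depends on $f$ and $\phi$.

\begin{table}[h]
\centering
\caption{Some disparities covered by the results ($0<\tau<1$, $\bar\tau=1-\tau$)}
\begin{tabular}{l|l}\hline
Divergence & $\phi(t)$\\\hline\hline
Total variation & $|t-1|/2$\\
Likelihood divergence (LD) & $t\log t-t+1$\\
Its adjoint (KLD) & $t-1-\log t$\\
PD & $[t^{\lambda+1}-1-(\lambda+1)(t-1)]/[\lambda(\lambda+1)]$\\
GKL & $(t/\bar\tau)\log t-(t/\bar\tau+1/\tau)\log(\tau t+\bar\tau)$\\
GSD with $\alpha=0$ & $[(\tau t^{1+\gamma}+\bar\tau)^{1/(1+\gamma)}-\tau t-\bar\tau]/(\tau\bar\tau\gamma)$\\\hline
\end{tabular}
\label{TAB:phi}
\end{table}

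The classical theory of (\ref{EQ:MAT}) inserts the relative frequencies into a divergence and lets $n$ grow with $k$ and
$g$ fixed. Results that hold for large or sparse tables are more recent, and mostly concern total variation.
For $c=0$, \cite{VV17} found the sample size required by each individual $f$, up to constants; see also \cite{BW19} and
\cite{BCG19}. For $c>0$ the problem is known as tolerant testing. Estimates of the distance \citep{VV11,JHW18} settle the
worst case over $f$ when $c$ and $\Delta$ are constants, and \cite{DKW18} compared several pairs of distances in the worst
case. The closest work to ours is that of \cite{CJKL22}, who described the dependence on the tolerance for total
variation, up to a logarithmic factor in the worst case and up to polylogarithmic factors for an individual $f$.
\cite{KMWB25} studied related problems for Gaussian sequences and smooth densities. To our knowledge, the critical gap
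for an arbitrary $f$ and $c$ has not been determined up to constants for total variation, and no theory covers
general disparities.

What, then, is the best MAT for a given tube, and how small a departure can it detect?
In Section \ref{SEC:modulus} we introduce a modulus built from one-cell Poisson problems.
In Section \ref{SEC:optimal} we derive a test from it and show that no other test does better by more than absolute
constants. Section \ref{SEC:illus} illustrates the results, and Section \ref{SEC:concl} concludes.
The proof of optimality is in the Appendix. Our contributions are the following.
\begin{itemize}
\item We characterize $\Delta_n^*(c)$ for all $f$, $\phi$ and $n$, and all $c$ in the range (\ref{EQ:range}) below.
The constants depend on none of these, and the gap may be arbitrarily small compared with $c$.
\item We show that a statistic of the form $\sum_x t_x(N_x)$, where the $N_x$ are cell counts, is always optimal in
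this sense, and we give a convex program for its terms.
\item We obtain the same conclusions when the tube and the alternative are defined by two different disparities.
\item We find the critical gap of Pearson's tube in closed form, and show that the Hellinger and KLD tubes behave very
differently from it.
\end{itemize}

\section{A Cellwise Modulus for the Adequacy Problem}\label{SEC:modulus}

\subsection{The Set-up and Basic Properties}

Throughout the paper we assume that
\begin{equation}
0\leq c<\phi(7/8)+\phi(9/8),
\label{EQ:range}
\end{equation}
and we define $r\in[0,1/8)$ by $\phi(1-r)+\phi(1+r)=c$. A \emph{block} is a non-empty proper set of cells.
For a block $G$ put
$$
a_G(u)=f(G)\,\phi\Big(\frac{u}{f(G)}\Big),\quad d_G(u)=a_G(u)+a_{G^c}(1-u),\quad J_G(s)=\{u\in[0,1]:d_G(u)\leq s\},
$$
and write $a_x,d_x,J_x$ when $G=\{x\}$. Both terms of $d_G$ vanish at $u=f(G)$ and increase as $u$ moves away from this
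point, so $J_G(s)$ is a compact interval containing $f(G)$. By Jensen's inequality,
$$
\sum_{x\in G}a_x(g_x)\geq a_G(g(G)),\qquad \rho(g,f)\geq d_G(g(G)).
$$
Equality holds for the distribution $g^{G,u}$ that gives mass $u$ to $G$ and is proportional to $f$ on $G$ and on $G^c$.
The function $p\,\phi(1+y/p)$ is non-increasing in $p$. Taking $G=\{x:g_x>f_x\}$ therefore shows that
\begin{equation}
\rho(g,f)\leq c\quad\Longrightarrow\quad \textstyle\sum_x|g_x-f_x|\leq 2r .
\label{EQ:TV}
\end{equation}
In particular $|u-f(G)|\leq r<1/8$ on $J_G(c)$. We shall also need the truncated terms
$$
a_x^{s}(u)=a_x\big(\mbox{the point of $J_x(s)$ nearest to $u$}\big),\qquad u\geq0,
$$
which are continuous and take values in $[0,s]$.

Le Cam's two-point argument takes the following form. If some test solves (\ref{EQ:MAT}) with $\Delta=\eps$, then
\begin{equation}
\rho(g,f)\leq c\ \mbox{ and }\ \sum_x\big(\sqrt{g_x}-\sqrt{g'_x}\big)^2\leq\frac1{16n}
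\quad\Longrightarrow\quad\rho(g',f)<c+\eps,
\label{EQ:LeCam}
\end{equation}
because the laws of the two samples are then within total variation $1/4$.

\subsection{The Modulus}

It is convenient to work with Poisson counts. Put $\nu_G(u)=u$ if $f(G)\leq1/2$, and $\nu_G(u)=1-u$ otherwise.
From two independent samples, each of size $\Poi(m)$, we obtain independent counts
$$
N_x\sim\Poi\big(m\,\nu_x(g_x)\big),\qquad x=1,\ldots,k.
$$
These are the ordinary cell counts of the first sample, with one exception: if $f_1>1/2$, then $N_1$ counts the
observations of the second sample that fall outside cell $1$.

A \emph{coupling} is a collection of independent random triples $(U_x,N_x,V_x)$ with values in
$J_x(c)\times\{0,1,\ldots\}\times[0,1]$. We think of $U_x$ and $V_x$ as a null and an alternative value of $g_x$, both
offered as explanations of the same count $N_x$. The \emph{cost} of cell $x$ measures how poor these explanations are:
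\begin{equation}
I_x=\E\,\LD\big(\mathcal L(N_x|U_x),\Poi(m\nu_x(U_x))\big)+\E\,\LD\big(\mathcal L(N_x|V_x),\Poi(m\nu_x(V_x))\big),
\label{EQ:cost}
\end{equation}
where $\mathcal L$ denotes the conditional law. A coupling is \emph{admissible} if
\begin{equation}
\sum_x\E\, a_x(U_x)\leq c,\qquad\sum_x\E|U_x-f_x|\leq2r,\qquad\sum_xI_x\leq4 .
\label{EQ:adm}
\end{equation}
Taking the supremum over admissible couplings, we define
\begin{equation}
\Omega_m(c,\Delta)=\sup\sum_x\E\big[a_x^{c+\Delta}(V_x)-a_x(U_x)\big],\qquad
\Delta_m^\circ(c)=\inf\{\Delta>0:\Omega_m(c,\Delta)<\Delta\}.
\label{EQ:Omega}
\end{equation}
Thus $\Omega_m$ is found by dividing the three budgets in (\ref{EQ:adm}) among the cells and solving a separate problem
in each cell. For uniform $f$, convexity allows all cells to be treated alike, and one problem remains.

\begin{remark}
If $U_x=u$ and $V_x=v$ are constants and $f_x\leq1/2$, the smallest cost is $m(\sqrt u-\sqrt v)^2$. This minimization of
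two likelihood divergences over a common argument is the operation by which \cite{PB03} and \cite{GB16} obtain the PD
family from a MAT. Allowing $U_x$ and $V_x$ to be random brings in the mixtures that govern sparse tables.
\end{remark}

\section{Additive Model Adequacy Tests and Their Optimality}\label{SEC:optimal}

\subsection{Construction of the Test}

The modulus yields a test by convex duality, in the spirit of \cite{GJN15}.

\begin{theorem}\label{THM:upper}
Suppose $\Omega_m(c,\Delta)<\Delta$. For every $s\in[0,c]$ there are bounded functions $t_1,\ldots,t_k$ such that
$T=\sum_xt_x(N_x)$ satisfies
$$
\E_g\,e^{T}\leq e^{-2}\ \mbox{ if }\rho(g,f)\leq s,\qquad \E_g\,e^{-T}\leq e^{-2}\ \mbox{ if }\rho(g,f)\geq s+\Delta .
$$
The test that rejects when $T>0$ thus has error probabilities at most $e^{-2}$.
\end{theorem}

\begin{proof}
We may assume that the alternative is not empty. Consider all collections of laws of pairs $(U_x,N_x)$ and $(V_x,N'_x)$,
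with $U_x\in J_x(c)$ and $V_x\in[0,1]$, such that
$$
\sum_x\E\,a_x(U_x)\leq s,\qquad\sum_x\E|U_x-f_x|\leq2r,\qquad\sum_x\E\,a_x^{c+\Delta}(V_x)\geq s+\Delta .
$$
They form a convex and weakly closed set. Define their total cost as in (\ref{EQ:cost}), with $N_x'$ in the second term.
For an array $z\in\ell^1$, let $W(z)$ be the least total cost subject to $P(N_x=j)-P(N'_x=j)=z_{xj}$ for all $x$ and $j$.

The cost is convex and weakly lower semicontinuous. Its sublevel sets are tight, since
$\E N_x$ and $\E N'_x$ are at most $I_x+m(e-1)$. On the integers, weak convergence of laws is convergence in $\ell^1$.
Hence $W$ is convex and lower semicontinuous, and its finite values are attained.
If $W(0)\leq4$, gluing the two pairs along their common count gives an admissible coupling for which the sum in
(\ref{EQ:Omega}) is at least $\Delta$. So $W(0)>4$, and the Fenchel--Moreau theorem provides a bounded array $t$ with
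$\langle t,z\rangle-W(z)\leq-4$ for all $z$.

Now let $\rho(g,f)\leq s$ and $\rho(g',f)\geq s+\Delta$. Choose $g''$ on the segment from $f$ to $g'$ with
$\rho(g'',f)=s+\Delta$. Each $g''_x$ belongs to $J_x(c+\Delta)$ and lies between $f_x$ and $g'_x$, so
$\sum_xa_x^{c+\Delta}(g'_x)\geq s+\Delta$. In view of (\ref{EQ:TV}), we may take $U_x=g_x$ and $V_x=g'_x$.
Give $N_x$ and $N'_x$ the corresponding Poisson laws tilted by $e^{t_x}$ and $e^{-t_x}$. Then $\langle t,z\rangle$ minus the
cost equals $\log\E_ge^T+\log\E_{g'}e^{-T}$, which is therefore at most $-4$. Take suprema over $g$ and $g'$, and add a
constant to $t_1$ to balance the two terms.
\end{proof}

\begin{remark}[The convex program]
Introducing multipliers $\lambda,\mu,\lambda'\geq0$ for the three constraints in the proof, one obtains suitable $t_x$ by
minimizing $\sum_x(\alpha_x+\beta_x)+\lambda s+2\mu r-\lambda'(s+\Delta)$ subject to
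$$
\log\E_u e^{t_x(N_x)}\leq\alpha_x+\lambda a_x(u)+\mu|u-f_x|,\qquad
\log\E_v e^{-t_x(N_x)}\leq\beta_x-\lambda'a_x^{c+\Delta}(v)
$$
for $u\in J_x(c)$ and $v\in[0,1]$. Each constraint involves one cell and one real variable.
Any feasible point of value at most $-4$ gives a test as in the theorem.
\end{remark}

\subsection{Optimality among All Tests}

Our main result is the converse of Theorem \ref{THM:upper}.

\begin{theorem}\label{THM:main}
There is an absolute constant $C$ with the following property, for all $k\geq3$, $f$, $\phi$ and $n$, and all $c$
satisfying (\ref{EQ:range}). If some test based on $n$ observations solves (\ref{EQ:MAT}) with $\Delta=\eps$, then
$\Omega_m(c,C\eps)<C\eps$ for all $m\geq Cn$. Consequently,
\begin{equation}
\frac1C\,\Delta^\circ_{Cn}(c)\ \leq\ \Delta_n^*(c)\ \leq\ \Delta^\circ_{n/20}(c).
\label{EQ:main}
\end{equation}
\end{theorem}

The first assertion is proved in the Appendix. The upper bound in (\ref{EQ:main}) follows from Theorem \ref{THM:upper},
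since the two Poisson samples with $m=n/20$ need more than $n$ observations with probability at most $1/10$.

\cite{VV11} and \cite{PW19} showed that linear estimators of additive functionals are nearly optimal, by turning
solutions of a dual program into product priors. We follow that strategy, but a product prior does not give a lower bound
for (\ref{EQ:MAT}) directly. Its total mass is random, and the value of $\rho$ may fluctuate by much more than the gap.
The dual objective may also be carried by rare, very large jumps. To overcome this we show that a test at the single
threshold $c$ can be converted into tests at a range of smaller thresholds, applied to unnormalized parts of the table.
These tests then control the jumps of a coupling at every scale.

\begin{corollary}\label{COR:main}
If any test solves (\ref{EQ:MAT}) with $n$ observations and gap $\eps$, then for every tolerance $s\leq c$ a test based on
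an additive statistic solves it with $20Cn$ observations and gap $C\eps$.
\end{corollary}

For total variation, the corollary gives an instance-optimal tolerant identity test at every tolerance below $1/8$.
As in the result of \cite{VV17} for $c=0$, only constant factors are lost in the sample size and in the gap.

One may also wish to define the tube by one divergence and to measure power by another. Let $\tilde\rho$ be a second
disparity of the form (\ref{EQ:rho}), with truncated terms $\tilde a_x^s$, and put
$\tilde\Omega_m(c,\Delta)=\sup\sum_x\E\,\tilde a_x^{\Delta}(V_x)$ over the same admissible couplings.

\begin{theorem}\label{THM:two}
For testing $\rho(g,f)\leq c$ against $\tilde\rho(g,f)\geq\Delta$, Theorem \ref{THM:upper} (with $s=c$) and Theorem
\ref{THM:main} hold with $\tilde\Omega_m$ in place of $\Omega_m$.
\end{theorem}

\begin{remark}[Composite models]\label{REM:comp}
For a model $\mathcal F$ with $K$ elements, run the test for each $f\in\mathcal F$ on $O(\log 2K)$ subsamples, take
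majority votes, and accept if some $f$ is accepted. This tests $\min_{f\in\mathcal F}\rho(g,f)\leq c$ with $O(n\log2K)$
observations, at any gap exceeding $C\max_{f\in\mathcal F}\Delta^*_n(c)$. We do not claim that this is optimal.
\end{remark}

\section{Illustrations: Three Tubes from the PD Family}\label{SEC:illus}

After scaling, all members of the PD family agree to second order at $g=f$. Their tubes nevertheless differ greatly.
Below, $\asymp$ and $\gtrsim$ hide only absolute constants.

\begin{proposition}[Pearson's tube]
For $\phi(t)=(t-1)^2$, every $f$ and $n$, and $0\leq c<1/32$,
$$
\Delta_n^*(c)\ \asymp\ \frac{\sqrt k}{n}+\sqrt{\frac cn}+\frac{c^{3/4}}{f_k^{1/4}\sqrt n}+\frac1{n^2f_k}.
$$
\end{proposition}

\begin{proof}
With ordinary $\Poi(mg_x)$ counts and $m=n/10$, the statistic $\sum_x[(N_x-mf_x)^2-N_x]/(m^2f_x)$ has mean
$\rho=\rho(g,f)$ and variance
$$
\sum_x\Big[\frac{2g_x^2}{m^2f_x^2}+\frac{4g_x(g_x-f_x)^2}{mf_x^2}\Big]
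\leq4\Big[\frac k{m^2}+\frac\rho{m^2f_k}+\frac\rho m+\frac{\rho^{3/2}}{m\sqrt{f_k}}\Big].
$$
Chebyshev's inequality gives the upper bound, since $\sqrt{c/f_k}/n$ is a weighted geometric mean of the last two terms
in the statement.

For the lower bound, put $y=\sqrt{cf_k(1-f_k)}$ and $u=f_k+y$, so that $d_k(u)=c$. Applying (\ref{EQ:LeCam}) to
$g^{\{k\},u}$ and $g^{\{k\},u+\delta}$, with $\delta=\max\{\sqrt{u/n},1/n\}/64$, gives
$\Delta_n^*(c)\geq(2y\delta+\delta^2)/f_k$. This accounts for the last three terms.
Now let $m=Cn$. If $mf_k\sqrt k<1$, the fourth term dominates the first. Otherwise, for $\Delta\leq(k-1)/(m\sqrt k)$, put
$v=\min\{1/(m\sqrt k),\Delta/2\}$. For $x\geq2$ take $U_x=f_x$, $V_x=f_x\pm\sqrt{f_xv}$ with a random sign, and
$N_x\sim\Poi(mV_x)$; leave cell $1$ unperturbed. Then $V_x\in J_x(c+\Delta)$, and the chi-square bound gives
$I_x\leq\cosh(mv)-1\leq1/k$. Hence $\Omega_m(c,\Delta)\geq(k-1)v\geq\Delta$, and Theorem \ref{THM:main} yields the first term.
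\end{proof}

The next example uses moment matching, as in \cite{WY16}. By Theorem \ref{THM:main}, the construction needs neither
normalization nor concentration.

\begin{proposition}[The Hellinger tube]
Let $\phi(t)=(\sqrt t-1)^2$ and let $f$ be uniform. If $k$ exceeds an absolute constant, $n\geq k\log k$, and $c\geq2/k$
satisfies (\ref{EQ:range}), then $\Delta_n^*(c)\gtrsim c\sqrt{k/(n\log k)}$.
\end{proposition}

\begin{proof}
Let $m=Cn$, $\ell=\lceil2\log k\rceil$ and $w=\ell/(20m)$, so that $[0,w]\subset[0,1/k]\subset J_x(c)$.
The best uniform approximation of $\sqrt u$ on $[0,w]$ by polynomials of degree $\ell$ has error
$\asymp\sqrt w/\ell$ \citep{B14}. Since $a_x(u)=u+1/k-2\sqrt{u/k}$, duality gives two laws on $[0,w]$ with the same first
$\ell$ moments, under which the means of $a_x$ differ by $\gtrsim\sqrt{w/k}/\ell$.
Their Poisson mixtures are within total variation $\sum_{i>\ell}(2mw)^i/i!\leq k^{-2}$.
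Couple the two counts maximally and condition on their being equal. The resulting triple has cost at most $4k^{-2}$, and the
means of $a_x$ change by $O(k^{-2}\sqrt{w/k})$. In each cell use this triple with probability $c$, and otherwise take
$U_x=V_x=1/k$ with a Poisson count. Since $c\leq2r$, the coupling is admissible. So
$\Omega_m(c,\Delta)\gtrsim ck\sqrt{w/k}/\ell$ for all $\Delta$, and (\ref{EQ:main}) applies.
\end{proof}

The KLD tube of \cite{LL09} is harder still. It contains $g^{\{k\},u}$ with $u=f_ke^{-c/f_k}$, whereas $g^{\{k\},0}$ is at
infinite divergence from $f$. The two sample laws are within total variation $nu$, so $\Delta_n^*(c)=\infty$ whenever
$n<e^{c/f_k}/(3f_k)$. Uniform power against the outside of this tube therefore needs a sample size exponential in $ck$.

\section{Concluding Remarks}\label{SEC:concl}

We have characterized the difficulty of testing the adequacy of a discrete distribution, for every disparity and every
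reference distribution. Statistics that add up one term per cell, as divergence statistics do, are always sufficient.
Their terms should be obtained from the tube by duality, and in general depend on the sample size and the tolerance.

The characterization is variational, and our constants are large. The limit in (\ref{EQ:range}) was chosen for
convenience. The members of the GSD family with $\alpha>0$ are not disparities and are not covered.
The main remaining question is whether a comparable formula holds for composite models, for which Remark \ref{REM:comp}
gives only an upper bound.

\appendix
\section{Proofs of Theorems \ref{THM:main} and \ref{THM:two}}

Fix a test $\Psi$ that solves (\ref{EQ:MAT}) with $n$ observations and $\Delta=\eps$. We shall show that, when $m/n$
exceeds an absolute constant,
\begin{equation}
\Omega_m(c,\Delta)\leq\Delta/8+C_0\,\eps\qquad\mbox{for all }\Delta\geq\eps,
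\label{EQ:goal}
\end{equation}
with $C_0$ absolute. This proves Theorem \ref{THM:main}. We use the entropy inequality
$\E_PX\leq\LD(P,Q)+\log\E_Qe^X$, and the following consequences of Chernoff's bound for $N\sim\Poi(\lambda)$:
\begin{equation}
P\big((\sqrt N-\sqrt\lambda)^2\geq t\big)\leq2e^{-t},\qquad\E\exp\big\{(\sqrt N-\sqrt\lambda)^2/2\big\}\leq3 .
\label{EQ:Poi}
\end{equation}

\subsection{Moving Mass between Two Blocks}

Put $h=1/(200\sqrt n)$ and $\delta(v)=\max\{\sqrt{v/n},1/n\}/64$. If $|\sqrt v-\sqrt{v'}|\leq h$, then
$|v-v'|\leq\delta(\min\{v,v'\})$.
Suppose that $g$ is proportional to $f$ on each of two disjoint blocks, and gives each of them mass at least $v/8$.
Moving a mass $\delta\leq\delta(v)$ from one to the other, preserving proportionality, will be called a \emph{small move}.
Since $(\sqrt{w\pm\delta}-\sqrt w)^2\leq\min\{\delta,\delta^2/w\}$, it follows from (\ref{EQ:LeCam}) that a small move
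from a point with $\rho\leq c$ ends at a point with $\rho<c+\eps$.

\begin{lemma}\label{LEM:step}
Let $G$ be a block, $u\in J_G(c)$, $u'\in[0,1]$ and $|\sqrt{\nu_G(u)}-\sqrt{\nu_G(u')}|\leq h$. Then $d_G(u')<c+\eps$.
If $G^c$ has at least two cells, then also $|a_G(u')-a_G(u)|\leq2\eps$.
\end{lemma}

\begin{proof}
Exchanging $G$ and $G^c$ if necessary, let $p=f(G)\leq1/2$ and $q=1-p$. Then $u\leq5/8$, so the passage from $g^{G,u}$ to
$g^{G,u'}$ is a small move. This proves the first claim.

Write $a(u)=a_G(u)$ and $\bar a(u)=a_{G^c}(1-u)$. For the second claim we must bound the change of $\bar a$ in all cases,
and that of $a$ when $G^c$ has at least two cells. It suffices to consider a step of length $\delta\leq\delta(u)$ leading
away from $p$, from a point $u\in J_G(c)$. Indeed, if the two points lie on the same side of $p$, we start from the one
nearer to $p$. Otherwise we reach each of them from $p$, where $a$ and $\bar a$ vanish.

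\emph{Case 1: steps to the right.} Let $u^+$ be the right endpoint of $J_G(c)$, so that $d_G(u^+)=c$. For
$\delta\leq\delta(u^+)$, a small move shows that $a$ and $\bar a$ each increase by less than $\eps$ over
$[u^+,u^++\delta]$. By convexity the same holds over $[u,u+\delta]$ for all $u\in[p,u^+]$.

\emph{Case 2: the function $\bar a$, for a step to the left from $u=p-y$.} We have
$$
d_G(p+yp/q)\leq p\,\phi(1+y/q)+q\,\phi(1-y/q)\leq q\,\phi(1+y/q)+p\,\phi(1-y/p)=d_G(u)\leq c .
$$
Hence $1+y/q\leq u^+/p$. The increase of $\bar a$ is
$\int_0^\delta\phi'(1+(y+t)/q)\,dt\leq\int_0^\delta\phi'((u^++t)/p)\,dt$, which is less than $\eps$ by Case 1.

\emph{Case 3: the function $a$, for a step to the left.} If $p\geq1/4$, the left endpoint of $J_G(c)$ is at least $1/8$,
and $d_G=c$ there. We then argue as in Case 1. Suppose that $p<1/4$. Let $j$ be a cell of $G^c$ with the smallest $f_j$, and
let $R=G^c\setminus\{j\}$, so that $f(R)\geq3/8$. Starting from $g^{G,u}$, transfer mass from $R$ to $j$ until $\rho=c$.
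By (\ref{EQ:TV}) this happens at a point $g$ with $g(R)\geq1/4$, and clearly $g_j\geq f_j$.

If $f_j\geq p$, move the mass $\delta$ from $G$ to $j$. This small move does not decrease the term of $j$, so $a$ increases by
less than $\eps$. If $f_j<p$, move it from $G$ to $R$. The term of $R$ can decrease only if $g(R)<f(R)$. Since now
$p\leq f(R^c)<1/2$, Case 1 for the block $R^c$ shows that the decrease is less than $\eps$.
So $a$ increases by less than $2\eps$.
\end{proof}

\subsection{From One Threshold to Many}

Let $S$ be either $\{3,5,\ldots\}$ or $\{4,6,\ldots\}$, the latter being ignored if it is empty. Let $R$ be the complement
of $S\cup\{2\}$. The ordering of the cells gives $f(R)\geq\max\{f(S),f_2\}$, so $f(R)\geq1/3$ and $f(S)\leq1/2$.
For $\theta\in[0,1]^S$ and $z\geq0$ put
$$
M=\sum_{x\in S}\theta_x,\qquad A(\theta)=\sum_{x\in S}a_x(\theta_x),\qquad B(M,z)=a_2(f_2+z)+a_R(1-M-f_2-z),
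$$
with $B=\infty$ if the last argument is negative. Thus $A(\theta)+B(M,z)$ is the disparity of the distribution $g(\theta,z)$
that equals $\theta$ on $S$, equals $f_2+z$ at cell $2$, and is proportional to $f$ on $R$.
Write $\rho_0(\theta)=A(\theta)+B(M,0)$, and recall that $A(\theta)\geq a_S(M)$.

If $a_S(M)+B(M,z)\leq c$ and $|\sqrt{M'}-\sqrt M|\leq h/4$, then
\begin{equation}
1-M'-f_2-z\geq1/5\qquad\mbox{and}\qquad|B(M',z)-B(M,z)|\leq2\eps .
\label{EQ:stable}
\end{equation}
To see this, note that $1-M-f_2-z$ lies in $J_R(c)$ and so is at least $5/24$, while $M\leq5/8$ gives $|M-M'|\leq h/2$.
Under either definition of $\nu_R$, the value of $\sqrt{\nu_R}$ changes by at most $h$, and Lemma \ref{LEM:step} applies.

For a random triple $(\theta,N,\theta')$ of vectors indexed by $S$, define the cost as in (\ref{EQ:cost}), using products of
Poisson laws. For independent cells it is the sum of the cell costs. Let $M'$ be the sum of the coordinates of $\theta'$.

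\begin{lemma}\label{LEM:compare}
There is an absolute constant $L$ such that, if $m\geq Ln$, $\sigma\geq100\eps$ and $(\theta,N,\theta')$ has cost at most
$4$, then the following hold with probability at least $1-10^{-5}$.
\begin{enumerate}
\item[(i)] If $\rho_0(\theta)\leq c$, then $\rho_0(\theta')<c+\eps$ and $|B(M',0)-B(M,0)|\leq2\eps$.
\item[(ii)] If $\rho_0(\theta)\leq c/4$, then $|A(\theta')-A(\theta)|\notin[\sigma,32\sigma]$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: simulation.} Fix $z$, and let the $N_x\sim\Poi(m\theta_x)$, $x\in S$, be independent, where $\theta$ is unknown
and $1-M-f_2-z\geq1/5$. Split the counts at random into two independent halves. The total of the first half gives an unbiased
estimate of $M$ with variance $2M/m$; let $\tilde M$ be this estimate truncated at $1-f_2-z$. The second half, in random order,
is a list of $K'\sim\Poi(mM/2)$ independent labels with law $\theta/M$. Generate $n$ observations, each of which is the next
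label with probability $\tilde M$, is cell $2$ with probability $f_2+z$, and is otherwise drawn from $f$ restricted to $R$.

The number $K$ of labels required is independent of $K'$, so $P(K>K')\leq\E K\cdot\E(K'+1)^{-1}\leq2n/m$.
With an unlimited list, the law of one observation given $\tilde M$ has chi-square divergence at most
$(\tilde M-M)^2(1/M+5)$ from $g(\theta,z)$, and this has mean at most $12/m$. (If $M=0$, the simulation is exact.)
By Pinsker's inequality, the simulated sample is within total variation $\sqrt{6n/m}+2n/m$ of a true one.

Apply $\Psi$ to samples simulated from several independent portions of the counts, and take a majority vote.
This gives a randomized test $\Psi_z$ of $A(\theta)+B(M,z)\leq c$ against $A(\theta)+B(M,z)\geq c+\eps$.
Its error probability tends to zero as $m/n\to\infty$, uniformly in all other quantities, provided that
$1-M-f_2-z\geq1/5$. We say that $\Psi_z$ \emph{errs at} $\theta$ if this condition holds, $\theta$ belongs to one of the two
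hypotheses, and $\Psi_z$ chooses the other.

\emph{Step 2: a family of thresholds.} Consider pairs $(M_0,s)$ with $\sqrt{M_0}\in\sqrt{f(S)}+(h/8)\mathbb Z$ and
$s\in(\sigma/5)\mathbb Z$. Call such a pair \emph{usable} if $a_S(M_0)\leq s\leq c/2$ and $B(M_0,0)\leq c/2$.
At the value of $z$ that leaves no mass on $R$, (\ref{EQ:TV}) gives $B(M_0,z)>c-a_S(M_0)\geq c-s$. So for each usable pair we
can fix $z$ with $B(M_0,z)=c-s$. By (\ref{EQ:stable}), if $|\sqrt M-\sqrt{M_0}|\leq h/4$ and this $\Psi_z$ does not err at
$\theta$, then
\begin{equation}
\Psi_z\mbox{ accepts if }A(\theta)\leq s-2\eps,\qquad\Psi_z\mbox{ rejects if }A(\theta)\geq s+3\eps .
\label{EQ:thr}
\end{equation}

Say that $N$, together with the independent auxiliary randomness, is \emph{faithful} to $\theta$ if three things hold:
$|(\sum_xN_x/m)^{1/2}-\sqrt M|\leq h/16$; the test $\Psi_0$ does not err at $\theta$; and neither does the test of any usable
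pair with $|\sqrt M-\sqrt{M_0}|\leq h/4$ and $|s-A(\theta)|\leq32\sigma$.
There are at most $5\cdot321$ such pairs. By Step 1 and (\ref{EQ:Poi}), Poisson counts with means $m\theta_x$ are unfaithful
to $\theta$ with probability at most $\beta$, where $\beta\to0$ uniformly as $m/n\to\infty$.
For a triple of cost at most $4$, the data processing inequality bounds this probability by $(4+\log2)/\log(1/\beta)$, and
likewise for $\theta'$. Hence, for large $L$, the counts are faithful to both $\theta$ and $\theta'$ with probability at least
$1-10^{-5}$.

\emph{Step 3: conclusion.} On that event, $|\sqrt M-\sqrt{M'}|\leq h/8$. If $\rho_0(\theta)\leq c$, then (\ref{EQ:stable})
holds with $z=0$, and $\Psi_0$ accepts. This gives (i).

Suppose that $\rho_0(\theta)\leq c/4$ and $A_+-A_-\in[\sigma,32\sigma]$, where $A_-\leq A_+$ are the values $A(\theta)$ and
$A(\theta')$ in order. By (i), $c>\sigma-\eps$. Since $A_-\leq c/4$, the interval
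$[A_-+2\eps,\ \min\{A_+-3\eps,c/2\}]$ has length at least $\sigma/5$, and so contains a grid point $s$.
If $f(S)$ lies between $M$ and $M'$, let $M_0=f(S)$. Otherwise, obtain $M_0$ by rounding towards $f(S)$ whichever of $M$ and
$M'$ is nearer to it. Then $\sqrt{M_0}$ is within $h/4$ of both $\sqrt M$ and $\sqrt{M'}$. Moreover
$a_S(M_0)\leq\min\{a_S(M),a_S(M')\}\leq A_-$ and $B(M_0,0)\leq B(M,0)\leq c/4$. So $(M_0,s)$ is usable, and by
(\ref{EQ:thr}) its test both accepts and rejects. This contradiction proves (ii).
\end{proof}

\subsection{Bounding the Modulus}

From now on $m\geq4Ln$ and $\iota:=1/(mh^2)\leq10^{-5}$, and we fix an admissible coupling. Put
$$
\zeta_x=\big|\sqrt{N_x/m}-\sqrt{\nu_x(U_x)}\big|/h,\qquad\zeta'_x=\big|\sqrt{N_x/m}-\sqrt{\nu_x(V_x)}\big|/h .
$$
By (\ref{EQ:Poi}) and the entropy inequality applied conditionally on $U_x$, every event $E$ determined by $U_x$ satisfies
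\begin{equation}
\E[\zeta_x^2;E]\leq2\iota\,\{I_x+2P(E)\}.
\label{EQ:zeta}
\end{equation}
The same holds for $\zeta'_x$ and events determined by $V_x$.

To \emph{thin} the coupling at rate $\eta$, keep each cell of $S$ independently with probability $\eta$. In a cell that is not
kept, replace $U_x$ and $V_x$ by $f_x$, and $N_x$ by a $\Poi(mf_x)$ variable. By convexity, the resulting triple
$(\theta,N,\theta')$ has cost at most $4$. By (\ref{EQ:adm}) and Markov's inequality,
\begin{equation}
P\Big(A(\theta)\leq\frac c{16}\ \mbox{ and }\ \sum_{x\in S}|\theta_x-f_x|\leq\frac r{48}\Big)\geq1-112\eta .
\label{EQ:thin}
\end{equation}
Convexity of $\phi$ and $f(R)\geq1/3$ give $B(M,0)\leq\lambda c$ whenever $|M-f(S)|\leq\lambda r/3$ and $\lambda\leq1$.
In particular, $\rho_0(\theta)\leq c/8$ on the event in (\ref{EQ:thin}).

\begin{lemma}\label{LEM:far}
The events $F_x=\{V_x\notin J_x(c+\eps)\}$ satisfy $\sum_{x=1}^kP(F_x)\leq1/8$.
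\end{lemma}

\begin{proof}
By the first part of Lemma \ref{LEM:step}, $\zeta_x+\zeta'_x>1$ on $F_x$. For any event $E_x$ determined by $U_x$,
(\ref{EQ:zeta}) therefore gives
$$
P(E_x\cap F_x)\leq4\E[\zeta_x^2;E_x]+4\E[\zeta_x'^2;F_x]\leq16\iota\,\{I_x+P(E_x)+P(F_x)\}.
$$
In particular $P(F_1)+P(F_2)\leq192\iota$. It remains to show that $\Phi=\sum_{x\in S}P(F_x)$ is less than $1/20$ for each
choice of $S$. Suppose not, and let $E_x=\{a_x(U_x)>c/2\mbox{ or }|U_x-f_x|>r/12\}$. Then $\sum_xP(E_x)\leq26$, so that
$\sum_{x\in S}P(F_x\setminus E_x)\geq\Phi/2$.

Thin at rate $\eta=\min\{1/500,1/(4\Phi)\}$. For $x\in S$, consider the event that $x$ is kept, $F_x\setminus E_x$ occurs,
$F_y$ fails for every other kept cell $y$, and the two bounds in (\ref{EQ:thin}) hold for the sums over $S\setminus\{x\}$.
These events are disjoint, and by independence each has probability at least $\eta P(F_x\setminus E_x)/2$.
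Their union thus has probability at least $\eta\Phi/4\geq1/40000$. On each of them,
$\rho_0(\theta)\leq c/2+c/16+5c/16\leq c$, while $\rho_0(\theta')\geq d_x(V_x)>c+\eps$.
This contradicts Lemma \ref{LEM:compare}(i).
\end{proof}

Put $b_x=a_x^{c+\eps}$ and $D_x=b_x(V_x)-b_x(U_x)$. On either side of $f_x$, the increments of $a_x$ are at most those of
$d_x$. Hence $a_x^{c+\Delta}(V_x)\leq b_x(V_x)+\Delta1_{F_x}$, and
\begin{equation}
\sum_x\E\big[a_x^{c+\Delta}(V_x)-a_x(U_x)\big]\leq\Delta/8+\sum_x\E D_x .
\label{EQ:reduce}
\end{equation}
For the same reason, $b_x$ varies by at most $\eps$ on each side of $J_x(c)$. Inside $J_x(c)$ we can apply Lemma
\ref{LEM:step} repeatedly, because $k\geq3$. It follows that
\begin{equation}
|b_x(u)-b_x(v)|\leq4\eps+2\eps\,\big|\sqrt{\nu_x(u)}-\sqrt{\nu_x(v)}\big|/h .
\label{EQ:Lip}
\end{equation}
For $x\in S$ this holds for all $u,v\geq0$. Together with (\ref{EQ:zeta}), it gives $\E|D_x|\leq5\eps$ for every $x$, which
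disposes of cells $1$ and $2$. For the other cells we first control the large jumps. Let $\sigma_0=1000\eps$.

\begin{lemma}\label{LEM:jump}
There is an absolute constant $C_1$ such that $\sum_{x\in S}\E[\,|D_x|;|D_x|>2\sigma_0]\leq C_1\eps$.
\end{lemma}

\begin{proof}
Since $|D_x|\leq c+\eps$, we may assume that $c\geq1600\eps$. Define
$$
\psi_x(u)=P\big(|b_x(N/m)-b_x(u)|\geq\sigma_0\big)^{1/2},\qquad N\sim\Poi(mu).
$$

\emph{Step 1: if $\rho_0(\theta)\leq c/4$, then $\sum_{x\in S}\psi_x(\theta_x)\leq8$.}
Let $u_x^+$ and $u_x^-$ be the points nearest to $\theta_x$, on its right and left, at which $|b_x-b_x(\theta_x)|=\sigma_0$.
They lie in $J_x(c+\eps)$, where $b_x=a_x$. Put $m_1=m/4$ and
$K_x^\pm=\LD(\Poi(m_1u_x^\pm),\Poi(m_1\theta_x))$, with $K_x^\pm=\infty$ if there is no such point.
Chernoff's bound gives $\psi_x(\theta_x)\leq e^{-2K_x^+}+e^{-2K_x^-}$. So it suffices to show that
$\sum_xe^{-2K_x}\leq e^2/2$ for each sign, which we now drop.

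If this fails, choose weights $0\leq w_x\leq e^{-2(K_x+1)}$ with sum $1/2$. Under $\Poi(m_1u_x)$, the positive part of the
log-likelihood ratio against $\Poi(m_1\theta_x)$ has mean at most $K_x+1$. Hence the log-likelihood ratio is at most
$2(K_x+1)$ with probability at least $1/2$. Let $Q_x$ be $\Poi(m_1u_x)$ conditioned on this event. Independently in each
cell, take $\theta'_x=u_x$ and $N_x\sim Q_x$ with probability $w_x$, and otherwise take $\theta'_x=\theta_x$ and
$N_x\sim\Poi(m_1\theta_x)$.

At intensity $m_1$, the second term of the cost (\ref{EQ:cost}) is at most $w_x\log2$. Let $\Lambda\leq2/w_x$ be the density
of $Q_x$ with respect to $P_x=\Poi(m_1\theta_x)$. The first term is
$$
(1-w_x)\,\E_{P_x}\log(1-w_x+w_x\Lambda)+w_x\,\E_{Q_x}\log(1-w_x+w_x\Lambda)\leq w_x\log3,
$$
by Jensen's inequality. So the total cost is less than $4$. With probability at least $1/4$, exactly one cell is changed, and
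then $|A(\theta')-A(\theta)|=\sigma_0$. This contradicts Lemma \ref{LEM:compare}(ii).

\emph{Step 2: averaging.} Thin the admissible coupling at rate $1/500$. Then $\rho_0(\theta)\leq c/8$ with probability at least
$3/4$. When the conclusions of Lemma \ref{LEM:compare} with $\sigma=c/16$ also hold, we have
$|A(\theta')-A(\theta)|<c+\eps\leq32\sigma$, hence $|A(\theta')-A(\theta)|<c/16$, and so
$\rho_0(\theta')\leq c/8+c/16+2\eps\leq c/4$. By Step 1, each of $\sum_x\psi_x(\theta_x)$ and $\sum_x\psi_x(\theta'_x)$ is at
most $8$ with probability at least $1/2$. These are sums of independent variables in $[0,1]$, so by Chebyshev's inequality
their means are at most $16$. Therefore
$$
\sum_{x\in S}\E\big[\psi_x(U_x)+\psi_x(V_x)\big]\leq16000 .
$$

\emph{Step 3: change of measure.} Let $e_x=|b_x(N_x/m)-b_x(U_x)|$, and define $e_x'$ in the same way from $V_x$.
If $N_x$ were Poisson given $U_x$, then (\ref{EQ:Lip}) and (\ref{EQ:Poi}) would bound the conditional mean of
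$\exp(2e_x/\eps)\leq\exp(12+\zeta_x^2)$ by $3e^{12}$. The entropy inequality, $\log y\leq y-1$ and the Cauchy--Schwarz
inequality now give, under the coupling,
$$
\E[e_x;e_x\geq\sigma_0]\leq\eps\,\big\{I_x+\sqrt3\,e^6\,\E\psi_x(U_x)\big\},
$$
and likewise for $e'_x$. It remains to sum over $x$, using
$|D_x|1\{|D_x|>2\sigma_0\}\leq2e_x1\{e_x\geq\sigma_0\}+2e'_x1\{e'_x\geq\sigma_0\}$.
\end{proof}

\begin{proof}[Proof of (\ref{EQ:goal})]
Let $\bar D_x=D_x1\{|D_x|\leq2\sigma_0\}$ and $\Gamma=\sum_{x\in S}\E\bar D_x$. Thin at rate $\eta=10^{-3}/(113+C_1)$, and
let $Z$ be the sum of $\bar D_x$ over the kept cells. By (\ref{EQ:thin}) and Lemmas \ref{LEM:far} and \ref{LEM:jump}, with
probability at least $1-10^{-3}$ we have $\rho_0(\theta)\leq c/4$, and no kept cell satisfies $F_x$ or $|D_x|>2\sigma_0$.
In that case $A(\theta')-A(\theta)=Z$.

Suppose that $\E Z=\eta\Gamma\geq2\sigma_0$, and put $v=(\E Z^2)^{1/2}\geq2\sigma_0$. The centered summands of $Z$ are independent
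and bounded by $2v$, so $\E(Z-\E Z)^4\leq7v^4$ and $\E Z^4\leq64v^4$. The Paley--Zygmund and Chebyshev inequalities give
$$
P(v/2\leq|Z|\leq16v)\geq\frac9{1024}-\frac1{256}>10^{-3}+10^{-5}.
$$
This contradicts Lemma \ref{LEM:compare}(ii) with $\sigma=v/2$. Hence $\Gamma<2\sigma_0/\eta$, and
$\sum_{x\in S}\E D_x\leq(2000/\eta+C_1)\eps$. Adding the bounds for the two choices of $S$ and for cells $1$ and $2$, we obtain
(\ref{EQ:goal}) from (\ref{EQ:reduce}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:two}]
The proof of Theorem \ref{THM:upper} applies with the third constraint replaced by
$\sum_x\E\,\tilde a_x^\Delta(V_x)\geq\Delta$. For the converse, suppose that a test separates $\rho\leq c$ from
$\tilde\rho\geq\eps$, and mark with a tilde the quantities formed from $\tilde\rho$. The conclusion of (\ref{EQ:LeCam}) becomes
$\tilde\rho(g',f)<\eps$. The first conclusions of Lemma \ref{LEM:step} and of Lemma \ref{LEM:compare}(i) become
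$\tilde d_G(u')<\eps$ and $\tilde\rho_0(\theta')<\eps$. Their proofs are unchanged; the latter uses only $\Psi_0$, the total
count and the first part of (\ref{EQ:stable}). These two conclusions are all that Lemma \ref{LEM:far} requires, so it holds
with $F_x=\{V_x\notin\tilde J_x(\eps)\}$.

After thinning at rate $1/500$, we have $\sum_{x\in S}\tilde a_x^\eps(\theta'_x)\leq\tilde\rho_0(\theta')<\eps$ with
probability at least $1/2$. The summands are independent and lie in $[0,\eps]$, so the mean of the sum is at most $16\eps$.
Since $\tilde a_x^\Delta(V_x)\leq\tilde a_x^\eps(V_x)+\Delta1_{F_x}$ for $\Delta\geq\eps$, we conclude that
$\tilde\Omega_m(c,\Delta)\leq\Delta/8+16002\,\eps$.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Balakrishnan and Wasserman(2019)]{BW19}
Balakrishnan, S. and Wasserman, L. (2019). Hypothesis testing for densities and high-dimensional multinomials: sharp local
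minimax rates. \emph{Ann. Statist.} 47, 1893--1927.

\bibitem[Bernstein(1914)]{B14}
Bernstein, S. (1914). Sur la meilleure approximation de $|x|$ par des polynomes de degr\'es donn\'es.
\emph{Acta Math.} 37, 1--57.

\bibitem[Blais et~al.(2019)]{BCG19}
Blais, E., Canonne, C. L. and Gur, T. (2019). Distribution testing lower bounds via reductions from communication complexity.
\emph{ACM Trans. Comput. Theory} 11(2).

\bibitem[Canonne et~al.(2022)]{CJKL22}
Canonne, C. L., Jain, A., Kamath, G. and Li, J. (2022). The price of tolerance in distribution testing.
\emph{Proc. 35th Conference on Learning Theory}.

\bibitem[Cressie and Read(1984)]{CR84}
Cressie, N. and Read, T. R. C. (1984). Multinomial goodness-of-fit tests. \emph{J. Roy. Statist. Soc. B} 46, 440--464.

\bibitem[Daskalakis et~al.(2018)]{DKW18}
Daskalakis, C., Kamath, G. and Wright, J. (2018). Which distribution distances are sublinearly testable?
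\emph{Proc. 29th ACM-SIAM Symposium on Discrete Algorithms}.

\bibitem[Ghosh and Basu(2016)]{GB16}
Ghosh, A. and Basu, A. (2016). A new family of divergences originating from model adequacy tests and application to robust
statistical inference. arXiv:1611.05224.

\bibitem[Goldenshluger et~al.(2015)]{GJN15}
Goldenshluger, A., Juditsky, A. and Nemirovski, A. (2015). Hypothesis testing by convex optimization.
\emph{Electron. J. Statist.} 9, 1645--1712.

\bibitem[Hodges and Lehmann(1954)]{HL54}
Hodges, J. L. and Lehmann, E. L. (1954). Testing the approximate validity of statistical hypotheses.
\emph{J. Roy. Statist. Soc. B} 16, 261--268.

\bibitem[Jiao et~al.(2018)]{JHW18}
Jiao, J., Han, Y. and Weissman, T. (2018). Minimax estimation of the $L_1$ distance.
\emph{IEEE Trans. Inform. Theory} 64, 6672--6706.

\bibitem[Kania et~al.(2025)]{KMWB25}
Kania, L., Manole, T., Wasserman, L. and Balakrishnan, S. (2025). Testing imprecise hypotheses. arXiv preprint.

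\bibitem[Liu and Lindsay(2009)]{LL09}
Liu, J. and Lindsay, B. G. (2009). Building and using semiparametric tolerance regions for parametric multinomial models.
\emph{Ann. Statist.} 37, 3644--3659.

\bibitem[Park and Basu(2003)]{PB03}
Park, C. and Basu, A. (2003). The generalized Kullback-Leibler divergence and robust inference.
\emph{J. Stat. Comput. Simul.} 73, 311--332.

\bibitem[Polyanskiy and Wu(2019)]{PW19}
Polyanskiy, Y. and Wu, Y. (2019). Dualizing Le Cam's method for functional estimation, with applications to estimating the
unseens. arXiv:1902.05616.

\bibitem[Rudas et~al.(1994)]{RCL94}
Rudas, T., Clogg, C. C. and Lindsay, B. G. (1994). A new index of fit based on mixture methods for the analysis of
contingency tables. \emph{J. Roy. Statist. Soc. B} 56, 623--639.

\bibitem[Valiant and Valiant(2011)]{VV11}
Valiant, G. and Valiant, P. (2011). The power of linear estimators.
\emph{Proc. 52nd IEEE Symposium on Foundations of Computer Science}, 403--412.

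\bibitem[Valiant and Valiant(2017)]{VV17}
Valiant, G. and Valiant, P. (2017). An automatic inequality prover and instance optimal identity testing.
\emph{SIAM J. Comput.} 46, 429--455.

\bibitem[Wu and Yang(2016)]{WY16}
Wu, Y. and Yang, P. (2016). Minimax rates of entropy estimation on large alphabets via best polynomial approximation.
\emph{IEEE Trans. Inform. Theory} 62, 3702--3720.

\end{thebibliography}

\end{document}
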